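\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
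\newcommand{\Area}{\operatorname{Area}}
\newcommand{\mult}{\operatorname{mult}}

\title{Quasi-isometric rigidity for generic one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a hyperbolic group whose boundary is connected, has no local cut points, and has conformal dimension less than two. We prove that the quasi-isometries of $G$ have uniform constants up to bounded distance, and that all finitely generated groups quasi-isometric to $G$ act geometrically on one locally finite graph. We then show that a generic group with $m$ generators and $n\leq m-2$ relators satisfies these hypotheses and is equal to its own quasi-isometry group. In particular, generic one-relator groups on at least three generators are quasi-isometrically rigid, and two of them are quasi-isometric only if they are isomorphic. For $m\geq 3$ and any fixed number of relators, we prove that a generic group is action rigid.
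\end{abstract}

\maketitle

\section{Introduction}

A quasi-isometric rigidity theorem is often proved in two stages. One first shows that two quasi-isometric groups have a \emph{common model geometry}, that is, a proper geodesic metric space on which both act geometrically. One then shows that the group is \emph{action rigid}, meaning here that any group sharing a model geometry with it is virtually isomorphic to it. Stark--Woodhouse~\cite{SW} showed that these stages are independent problems even for hyperbolic groups. Free products of closed hyperbolic manifold groups are action rigid among residually finite groups, yet two of them can be quasi-isometric without virtually having a common model geometry.

The flexibility in these examples comes from a splitting, and one expects it to disappear when the group does not split. A group has the \emph{uniform quasi-isometry property} if there is a constant $K$ such that each of its quasi-isometries is at bounded distance from a $(K,K)$-quasi-isometry. Margolis--Shepherd--Stark--Woodhouse~\cite{MSSW} asked whether this property holds for every one-ended hyperbolic group that does not split over a virtually cyclic subgroup and is not a rank-1 lattice. They also conjectured that random groups are \emph{graphically discrete}: if such a group acts geometrically on a locally finite graph, then the automorphism group of the graph is compact-by-discrete.

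Outside of symmetric spaces, the known rigidity theorems for such hyperbolic groups rely on special structure. Examples are the theorems of Bourdon--Pajot~\cite{BP} and Xie~\cite{Xie} for Fuchsian buildings, of Bonk--Kleiner--Merenkov~\cite{BKM} and Ha\"issinsky~\cite{Hai} for groups with carpet boundary, and of Kapovich--Kleiner~\cite{KK} and~\cite{MSSW} for certain complexes of groups. The groups produced by a random presentation have no such structure. Their classification has been a problem since Gromov~\cite{Gromov} introduced them; see~\cite{Ollivier}. Kapovich--Schupp--Shpilrain~\cite{KSS} classified generic one-relator groups up to isomorphism. To our knowledge, quasi-isometric rigidity has not been established in any model of random groups.

In this paper we carry out both stages for generic groups of deficiency at least two. Fix $m\geq 2$ and $n\geq 1$, and let
\[
G=\langle s_1,\dots,s_m\mid r_1,\dots,r_n\rangle,
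\]
where the $r_i$ are independent, uniformly chosen, cyclically reduced words of length $l$. A property holds for a \emph{generic} group if its probability tends to $1$ as $l\to\infty$. We write $\QI(G)$ for the group of quasi-isometries of $G$ modulo bounded distance.

\begin{thm}\label{thm_main}
Let $G$ be a generic group with $m$ generators and $n$ relators, where $1\leq n\leq m-2$. Then the natural map $G\to\QI(G)$ is an isomorphism. Consequently, every finitely generated group quasi-isometric to $G$ has a finite normal subgroup whose quotient is isomorphic to a finite-index subgroup of $G$.
\end{thm}

\begin{coro}\label{cor_onerel}
A generic one-relator group on at least three generators is quasi-isometrically rigid. Two such groups are quasi-isometric if and only if they are isomorphic.
\end{coro}

The first stage of the proof does not use randomness. It answers the question of~\cite{MSSW} for all groups whose boundary has Ahlfors regular conformal dimension $\Confdim(\p G)$ less than two.

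\begin{thm}\label{thm_model}
Let $G$ be a hyperbolic group such that $\p G$ is non-empty, connected, and without local cut points, and suppose $\Confdim(\p G)<2$. Then $G$ has the uniform quasi-isometry property. Moreover, there is a connected, locally finite graph on which every finitely generated group quasi-isometric to $G$ acts geometrically.
\end{thm}

By Bowditch~\cite{Bow98}, the topological hypothesis says that $G$ is one-ended, is not virtually Fuchsian, and does not split over a two-ended subgroup. Neither hypothesis can be dropped. Simple surface amalgams have local cut points, and can be quasi-isometric without a common model geometry~\cite{SW19}. Closed hyperbolic $3$-manifold groups have conformal dimension exactly two, and both conclusions fail for them; see~\cite[Section 4]{SW} for the second.

Mackay~\cite{Mac16} proved that the conformal dimension of a generic group tends to $2$ as $l\to\infty$. To apply Theorem~\ref{thm_model} we need to know from which side it converges.

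\begin{thm}\label{thm_confdim}
If $G$ is a generic group with $m$ generators and $n\leq m-2$ relators, then $\Confdim(\p G)<2$.
\end{thm}

The second stage works for any number of relators. It proves the conjecture of~\cite{MSSW} in the few-relator model with at least three generators.

\begin{thm}\label{thm_action}
Let $G$ be a generic group with $m\geq3$ generators and $n\geq 1$ relators. If $Y$ is a model geometry for $G$, then $\Isom(Y)=K\rtimes G$ with $K$ compact. In particular, $G$ is graphically discrete and action rigid.
\end{thm}

Stark--Woodhouse~\cite{SW} asked whether a free product of one-ended residually finite hyperbolic groups is action rigid. Combining Theorem~\ref{thm_action} with~\cite[Theorem C]{MSSW} gives the following for generic factors.

\begin{coro}
A free product of finitely many generic groups, each with at least three generators, is action rigid within the class of virtually torsion-free groups.
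\end{coro}

We do not treat the density model, and the bound on $n$ in Theorem~\ref{thm_main} is needed for our proof of Theorem~\ref{thm_confdim}. The following therefore remains open.

\begin{question}
Is a generic group with $n\geq m-1$ relators quasi-isometrically rigid? For $m\geq 3$, our results reduce this to the uniform quasi-isometry property.
\end{question}

\subsection{A common model geometry}
A quasi-isometry of $G$ induces a quasisymmetric homeomorphism of $\p G$. Moduli and capacities are preserved by such a map only up to a constant that depends on the map, so they cannot bound its distortion. We replace them with a quantity preserved by every homeomorphism. Given a continuous function $u$ on $\p G$, cut its range into intervals of length $\eps$ and count the components of the preimages of these intervals. In Section~\ref{sec:model} we show that in dimension less than two this count controls the energy of $u$, provided the energy is finite. Finiteness is a qualitative condition, and all quasisymmetries preserve it. The distortion of the map thus drops out of the estimate.

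The proof is a length--area argument. Its closest relatives are Schramm's transboundary extremal length~\cite{Schramm} and the carpet modulus of Bonk--Merenkov~\cite{BM}, which count the holes of a planar set. Our count needs no planarity. It is a variant of total persistence~\cite{CEHM}.

\subsection{Recognizing the relators}
Once the quasi-isometries are uniform, $G$ is a uniform lattice in a locally compact group $H$, and one can average over $H/G$. The group $H$ acts on the second compactly supported cohomology of the Cayley complex, where each $2$-cell defines a class. In Section~\ref{sec:action} we prove that $H$ permutes these classes.

We first show that, on average, the image of such a class is a sum of polylogarithmically many $2$-cells, however large the quasi-isometry constants are. This step is inspired by Brooks' counting quasimorphisms~\cite{Brooks} and by Lazarovich's complexity bounds~\cite{Laz}. A coboundary expansion inequality, in the sense of Linial--Meshulam~\cite{LM}, then shows that the image is a single $2$-cell with high probability. Since all $G$-orbits in an $H$-orbit have the same mass, it is always a single $2$-cell.

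The geometry needed for this is developed in Section~\ref{sec:geometry}. We also use it in Section~\ref{sec:confdim} to prove Theorem~\ref{thm_confdim}, following the $\ell^p$-cohomological method of Bourdon--Kleiner~\cite{BK15} and Mackay~\cite{Mac16}.

\section{Preliminaries}

\begin{nota}
A \emph{continuum} is a compact connected set. We write $B(z,r)$ for a closed ball, $N_r(A)$ for an open neighborhood, and $\osc(u,E)=\sup_E u-\inf_E u$.
\end{nota}

\subsection{The boundary and its conformal dimension}

Let $G$ be a non-elementary hyperbolic group. Extension to the boundary identifies $\QI(G)$ with the group of quasisymmetric homeomorphisms of $\p G$~\cite{Paulin}. The number $\Confdim(\p G)$ is the infimum of those $s$ for which $\p G$ has an Ahlfors $s$-regular metric quasisymmetric to a visual metric. See~\cite{MT} for background.

\begin{defi}
Let $Z$ be a compact metric space with more than one point.
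\begin{enumerate}
\item $Z$ is \emph{$L$-annularly connected}, where $L\geq1$, if for all $p,x,y\in Z$ there is a continuum containing $x$ and $y$ all of whose points $z$ satisfy
\[
L^{-1}\min\{d(p,x),d(p,y)\}\leq d(p,z)\leq L\max\{d(p,x),d(p,y)\}.
\]
\item $Z$ is \emph{$s$-homogeneous} if there is $C$ such that, whenever $0<r\leq R$, an $r$-separated set of diameter at most $R$ has at most $C(R/r)^s$ points.
\end{enumerate}
\end{defi}

In an $L$-annularly connected space, any two points of $B(z,r)$ are joined by a continuum in $B(z,Lr)$.

\begin{lemma}\label{lem:metric}
If $G$ is as in Theorem~\ref{thm_model}, then $\p G$ has a metric, quasisymmetric to a visual metric, that is annularly connected and $s$-homogeneous for some $s<2$.
\end{lemma}

\begin{proof}
A visual metric is linearly connected by Bonk--Kleiner~\cite{BK05}. By Mackay~\cite[proof of Corollary 1.2]{Mac10}, there is $L'$ such that two points at distance between $r$ and $2r$ from $p$ are joined by an arc at distance between $r/L'$ and $2L'r$ from $p$. Since $\p G$ is connected, such arcs can be chained across consecutive annuli. So a visual metric is annularly connected. This condition is preserved by quasisymmetries, with a new constant, and Ahlfors $s$-regular metrics are $s$-homogeneous.
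\end{proof}

\begin{thm}[Bourdon--Kleiner {\cite[Theorem 3.8]{BK15}}]\label{thm:BK}
Let $G$ be a one-ended hyperbolic group and let $p\geq 1$. Consider the functions $u\colon G\to\R$ that extend continuously to $\p G$ and whose increments along the edges of a Cayley graph are in $\ell^p$. If their extensions separate the points of $\p G$, then $\Confdim(\p G)\leq p$.
\end{thm}

\subsection{Uniform groups of homeomorphisms}

We assume in this subsection that $G$ acts faithfully on $\p G$. This can be arranged by dividing by a finite normal subgroup.

\begin{defi}
A group $H\leqslant\Homeo(\p G)$ is \emph{uniform} if, for each $\tau>0$, the elements of $H$ that carry some $\tau$-separated triple to a $\tau$-separated triple form an equicontinuous family.
\end{defi}

The isometry group of a model geometry acts on $\p G$ by uniformly quasi-M\"obius maps, so its image is uniform.

\begin{lemma}\label{lem:uniform}
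Let $H$ be the closure in $\Homeo(\p G)$ of a uniform group containing $G$. Then $H$ is locally compact and acts properly on the space of distinct triples in $\p G$, and $G$ is a uniform lattice in $H$. There are quasi-isometries $\phi_h\colon G\to G$, with constants independent of $h\in H$, such that $\phi_h$ has boundary map $h$, depends measurably on $h$, and satisfies
\[
\phi_{ghg'^{-1}}(g'x)=g\,\phi_h(x)\qquad\text{for all } g,g',x\in G.
\]
\end{lemma}

\begin{proof}
Local compactness and properness follow from the Arzel\`a--Ascoli theorem. The group $G$ acts properly and cocompactly on distinct triples~\cite{Bow99}, so it is a uniform lattice.

Choose a relatively compact Borel set $D$ with $H=\bigsqcup_{g\in G}gD$, and define $\phi_h(x)$ by $hx\in\phi_h(x)D$. If $s$ is a generator, then $\phi_h(x)^{-1}\phi_h(xs)$ lies in the finite set $G\cap DsD^{-1}$. Likewise $x^{-1}\phi_{h^{-1}}(\phi_h(x))$ lies in a fixed finite set. So the $\phi_h$ are quasi-isometries with uniform constants.

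Fix a distinct triple $t$ and suppose $x_i\to\xi\in\p G$. After passing to a subsequence, two entries of $x_it$ converge to $\xi$. Then two entries of $hx_it\in\phi_h(x_i)Dt$ converge to $h\xi$. As $Dt$ is relatively compact, $\phi_h(x_i)\to h\xi$.
\end{proof}

\subsection{Generic presentations}\label{sec:generic}

\begin{nota}
Fix $m\geq3$ and $n\geq1$, and set
\[
q=2m-1,\qquad k=nl/m,\qquad \rho=\lceil(\log l)^2\rceil,\qquad l_0=\lfloor\tfrac1{10}\log_q l\rfloor.
\]
For a reduced word $w$, let $N(w)$ be the number of occurrences of $w$ in the cyclic words $r_1^{\pm1},\dots,r_n^{\pm1}$.
\end{nota}

\begin{lemma}\label{lem:generic}
A generic presentation satisfies the following.
\begin{enumerate}[\upshape(G1)]
\item $N(w)\leq1$ if $|w|=\rho+1$.
\item If $1\leq|w|\leq l_0$, then $N(w)/(kq^{1-|w|})$ is within $l^{-1/20}$ of $1$.
\item The numbers $N(a^{-1}b)$, indexed by unordered pairs $\{a,b\}$ of distinct letters from $s_1^{\pm1},\dots,s_m^{\pm1}$, are pairwise distinct.
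\end{enumerate}
\end{lemma}

\begin{proof}
Property (G1) is standard; pieces in fact have length $O(\log l)$~\cite[Section 2]{Mac12}.

A random reduced word is cyclically reduced with probability bounded away from zero. So for (G2) and (G3) we may use independent random reduced words, which are trajectories of a stationary, irreducible, aperiodic Markov chain. Subwords that wrap around change $N(w)$ by $O(|w|)$.

Ignoring these, $N(w)$ has mean $kq^{1-|w|}+O(|w|)$ and variance $O(l|w|)$. By Chebyshev's inequality it deviates from its mean by $l^{4/5}$ with probability $O(l_0l^{-3/5})$. There are $O(l^{1/10})$ words to consider, and each mean is at least a constant multiple of $l^{9/10}$. This gives (G2).

For (G3), the difference between the counts for two distinct pairs $\{a,b\}$ and $\{c,d\}$ is an additive functional of the chain with mean zero. By the central limit theorem, it stays bounded with probability tending to zero, provided it is nonzero on some cyclically reduced word. If $b=a^{-1}$, use the word $b$. Otherwise, let $t$ be a generator different from $a^{\pm1}$ and $b^{\pm1}$. The only pair that occurs in both of the cyclic words $a^{-1}bt$ and $a^{-1}bt^{-1}$ is $\{a,b\}$, so one of these words works.
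\end{proof}

In Sections~\ref{sec:geometry}--\ref{sec:action}, $G$ is given by a presentation satisfying (G1)--(G3), with $l$ sufficiently large in terms of $m$ and $n$. The constants $C$ and the terms $o(1)$ there depend only on $m$ and $n$, unless stated otherwise.

Let $X$ be the Cayley complex, with the path metric on its $1$-skeleton. We call its $2$-cells \emph{faces}. The number of faces containing a given reduced path with label $w$ is $N(w)$. We use the following facts of small cancellation theory; see~\cite[Chapter V]{LS}, and~\cite[Section 2]{GS} for convexity.
\begin{enumerate}[(S1)]
\item $G$ is torsion-free and hyperbolic, and $X$ is contractible.
\item The boundary of a face is an embedded cycle, and it contains every geodesic between two of its vertices. Two distinct faces that meet do so in a path with at most $\rho$ edges.
\item (Greendlinger's lemma.) A non-trivial cyclically reduced closed path either is the boundary of a face, or contains two edge-disjoint subpaths of length at least $l-3\rho$, each lying on a face. In particular, the $1$-skeleton has girth $l$.
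\end{enumerate}
Finally, by Champetier~\cite[Th\'eor\`eme 4.18]{Cha} (see also~\cite{Mac12}), the boundary of a generic group is a Menger curve. So it is connected and has no local cut points, and we assume this as well.

\section{A common model geometry}\label{sec:model}

The goal of this section is to prove the following theorem and to deduce Theorem~\ref{thm_model}.

\begin{thm}\label{thm:metric}
Let $Z$ be a compact metric space that is $L$-annularly connected and $s$-homogeneous with $s<2$. For each $\tau>0$, the quasisymmetric homeomorphisms of $Z$ that carry some $\tau$-separated triple to a $\tau$-separated triple form an equicontinuous family.
\end{thm}

In this section, constants depend only on $Z$ unless stated otherwise.

\subsection{Two energies}

The \emph{halo} of a non-degenerate continuum $E$ is the set $\hat E=N_{\diam E}(E)$.

\begin{defi}
Let $u\colon Z\to\R$ be continuous and let $\eps>0$.
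\begin{enumerate}
\item $P_u(\eps)$ is the supremum of the sizes of families of continua $E$ that have pairwise disjoint halos and satisfy $\osc(u,E)\geq\eps$.
\item $T_u(\eps)$ is the number of pairs $(I,A)$, where $I=[j\eps,(j+1)\eps]$ for some $j\in\Z$, and $A$ is a component of $u^{-1}(I)$ with $u(A)=I$.
\end{enumerate}
The \emph{metric energy} and the \emph{topological energy} of $u$ are
\[
P(u)=\sup_{\eps>0}\eps^2P_u(\eps)\qquad\text{and}\qquad T(u)=\sup_{\eps>0}\eps^2T_u(\eps).
\]
\end{defi}

Clearly $T(u\circ f)=T(u)$ for every homeomorphism $f$ of $Z$.

\begin{lemma}\label{lem:subdivide}
For each $\tau\in(0,1)$ there is $C_\tau$ with the following property. If $u$ is continuous and non-constant on a continuum $E$, then there is a continuum $E'$ whose halo lies in $N_{\tau\diam E}(E)$ and which satisfies $\osc(u,E')\geq\osc(u,E)/C_\tau$.
\end{lemma}

\begin{proof}
Cover $E$ by at most $C_\tau$ balls centered on $E$, of radius $r=\tau\diam E/(4L)$. As $u(E)$ is an interval, one ball $B(z,r)$ contains two points whose values differ by at least $\osc(u,E)/C_\tau$. Join them by a continuum $E'\subset B(z,Lr)$. Its halo lies in $B(z,3Lr)$.
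\end{proof}

\begin{lemma}\label{lem:finite}
If $P(u)<\infty$ and $f$ is quasisymmetric, then $P(u\circ f)<\infty$.
\end{lemma}

\begin{proof}
By quasisymmetry there is $\tau\in(0,1)$, depending on $f$, such that $f(\hat E)$ contains $N_{\tau\diam fE}(fE)$ for every continuum $E$. Lemma~\ref{lem:subdivide} then gives $P_{u\circ f}(\eps)\leq P_u(\eps/C_\tau)$.
\end{proof}

The next proposition is the heart of the argument. Its constant does not depend on the value of $P(u)$.

\begin{prop}\label{prop:coercive}
There is $C_0$ such that $P(u)\leq C_0T(u)$ for every continuous $u$ with $P(u)<\infty$.
\end{prop}

\begin{proof}
We will choose $t<1/(6L)$ and then $\sigma\leq1/4$, both depending only on $Z$. Let $E_1,\dots,E_M$ be continua with disjoint halos and $\osc(u,E_i)\geq\eps$.

The interval $u(E_i)$ contains at least $1/(2\sigma)$ intervals of the form $I=[j\sigma\eps,(j+1)\sigma\eps]$. For each of them, the boundary bumping theorem gives a subcontinuum of $E_i$ that $u$ maps onto $I$. Let $A_{i,I}$ be the component of $u^{-1}(I)$ containing it. Call $i$ \emph{confined} if $A_{i,I}\subset\hat E_i$ for some $I$. The halos are disjoint, so at most $T_u(\sigma\eps)$ indices are confined. Let $M'$ be the number of other indices.

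Suppose $i$ is not confined, and put $r=\diam E_i$. Choose a maximal $tr$-separated subset of $N_{r/2}(E_i)$, and consider the balls of radius $tr$ about its points. There are at most $C_1t^{-s}$ of them. The function $d(\cdot,E_i)$ takes every value in $[0,r]$ on $A_{i,I}$, so $A_{i,I}$ meets at least $1/(6t)$ of the balls. If a ball $B$ meets $A_{i,I}$ for $j$ different intervals $I$, then $\osc(u,B)\geq(j-2)\sigma\eps$. Therefore
\begin{equation}\label{eq:length}
\sum_B\osc(u,B)\ \geq\ \sigma\eps\Big(\frac1{12\sigma t}-2C_1t^{-s}\Big)\ \geq\ \frac{\eps}{24t},
\end{equation}
provided $\sigma\leq t^{s-1}/(48C_1)$.

For each ball $B=B(z,tr)$ on which $u$ is not constant, choose a continuum $E_B\subset B(z,Ltr)$ with $\osc(u,E_B)\geq\osc(u,B)$. Its halo lies in $B(z,3Ltr)\subset\hat E_i$. By homogeneity, the continua $E_B$ can be divided into $C_2$ classes so that halos in one class are disjoint. Here $C_1$ and $C_2$ do not depend on $t$.

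Now take these continua for all indices that are not confined. There are at most $C_1M't^{-s}$ of them, and for every $a>0$ at most $C_2P(u)/a^2$ of them have oscillation at least $a$. So the $j$th largest oscillation is at most $(C_2P(u)/j)^{1/2}$. Summing and using~\eqref{eq:length},
\[
\frac{M'\eps}{24t}\ \leq\ 2\big(C_1C_2\,P(u)\,M't^{-s}\big)^{1/2}.
\]
That is, $\eps^2M'\leq 48^2C_1C_2\,t^{2-s}P(u)$. Since $s<2$, we can choose $t$ so that the right side is at most $P(u)/2$. Then
\[
\eps^2M\leq\sigma^{-2}T(u)+P(u)/2.
\]
Take the supremum over all families and all $\eps$. As $P(u)$ is finite, $P(u)\leq2\sigma^{-2}T(u)$.
\end{proof}

\subsection{Uniform separation}

\begin{prop}\label{prop:separation}
There is $c_0>0$ with the following property. If $A$ and $B$ are non-degenerate continua with $\dist(A,B)\geq\diam A$, and $f$ is any quasisymmetric homeomorphism of $Z$, then
\[
\dist(fA,fB)\geq c_0\min\{\diam fA,\diam fB\}.
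\]
\end{prop}

\begin{proof}
Put $a=\diam A$ and $u=\min\{1,d(\cdot,A)/a\}$. Then $u=0$ on $A$, and $u=1$ outside $N_a(A)$, hence on $B$. We first bound both energies of $u$. Only $\eps\leq1$ needs to be considered.

A continuum on which $u$ oscillates by $\eps$ has diameter at least $\eps a$ and meets $N_a(A)$. So $P_u(\eps)\leq C\eps^{-s}$ by homogeneity. A component counted by $T_u(\eps)$ contains a point $z\in N_a(A)$ at which $u$ takes the middle value of its interval. Each point of $B(z,\eps a/(4L))$ is joined to $z$ by a continuum on which $u$ stays within $\eps/4$ of $u(z)$. So these points $z$ are $\eps a/(4L)$-separated, and $T_u(\eps)\leq C\eps^{-s}$. Thus $P(u)$ and $T(u)$ are at most $C$.

Let $v=u\circ f^{-1}$. By Lemma~\ref{lem:finite}, $P(v)$ is finite. Proposition~\ref{prop:coercive} gives
\begin{equation}\label{eq:upper}
P(v)\leq C_0T(v)=C_0T(u)\leq C_0C.
\end{equation}

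Write $d_0=\dist(fA,fB)$ and $D=\min\{\diam fA,\diam fB\}$, and choose $p\in fA$ at distance $d_0$ from $fB$. If $d_0\leq r<D/2$, then both $fA$ and $fB$ meet the sphere of radius $r$ about $p$. So there is a continuum, at distance between $r/L$ and $Lr$ from $p$, on which $v$ oscillates by $1$. Apply Lemma~\ref{lem:subdivide} with $\tau=1/(4L^2)$. We get a continuum on which $v$ oscillates by at least $1/C_\tau$, and whose halo is at distance between $r/(2L)$ and $2Lr$ from $p$. These halos are disjoint for $r=(8L^2)^jd_0$. Hence
\[
P(v)\geq C_\tau^{-2}\,\frac{\log(D/2d_0)}{\log(8L^2)}.
\]
Together with~\eqref{eq:upper}, this bounds $D/d_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Suppose $f$ carries a $\tau$-separated triple to a $\tau$-separated triple, and $d(fx,fx')\geq\eps$, where $\eps\leq\tau$. We bound $d(x,x')$ from below in terms of $\eps$ and $\tau$.

Two points $y,y'$ of the triple are at distance at least $\tau/2$ from $x$. Put $r_j=(4L^2)^jd(x,x')$, and let $J$ be the largest integer with $r_J<\tau/2$. For $1\leq j\leq J$, join one point of the sphere of radius $r_j$ about $x$ to all the others using annular connectedness, and take the closure of the union. This is a continuum $\Sigma_j$ that contains the sphere and lies at distance between $r_j/L$ and $Lr_j$ from $x$. For $i<j$ we have $\dist(\Sigma_i,\Sigma_j)\geq3Lr_i\geq\diam\Sigma_i$.

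Let $w\in f\Sigma_j$. One of $fx,fx'$ and one of $fy,fy'$ are at distance at least $\eps/2$ from $w$. These two points are joined by a continuum at distance at least $\eps/(2L)$ from $w$, and that continuum must meet $f\Sigma_j$. So $\diam f\Sigma_j\geq\eps/(2L)$.

By Proposition~\ref{prop:separation}, the sets $f\Sigma_1,\dots,f\Sigma_J$ are pairwise at distance at least $c_0\eps/(2L)$. Compactness of $Z$ bounds $J$ in terms of $\eps$, which gives the required bound on $d(x,x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_model}]
We may assume that $G$ acts faithfully on $Z=\p G$. By Lemma~\ref{lem:metric} and Theorem~\ref{thm:metric}, the group $\QI(G)\leqslant\Homeo(Z)$ is uniform. Let $H$ be its closure. By Lemma~\ref{lem:uniform}, every element of $H$ is the boundary map of a quasi-isometry with uniform constants. So $H=\QI(G)$, and $G$ has the uniform quasi-isometry property.

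We claim that $H$ is totally disconnected. Nearby maps $Z\to S^1$ are homotopic, so the identity component $H^\circ$ fixes every homotopy class of such maps. Every connected open subset of $Z$ contains a simple closed curve, since otherwise an interior point of an arc in it would be a local cut point. So if $h\in H^\circ$ is non-trivial, there is a simple closed curve $\gamma$ disjoint from $h\gamma$. The space $Z$ has a metric of Hausdorff dimension less than $2$, so its topological dimension is $1$. Hence there is a map $g\colon Z\to S^1$ that is a homeomorphism on $\gamma$ and constant on $h\gamma$. Then $g$ and $g\circ h$ are not homotopic, a contradiction.

The group $H$ is compactly generated, because it contains $G$ as a uniform lattice. So it acts continuously, properly and vertex-transitively on a connected, locally finite graph~\cite[Section 2.E]{CH}. A finitely generated group quasi-isometric to $G$ acts on $Z$ by quasisymmetries, and it acts properly and cocompactly on distinct triples. It therefore maps with finite kernel onto a uniform lattice of $H$, and so acts geometrically on this graph.
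\end{proof}

\section{The geometry of the Cayley complex}\label{sec:geometry}

We return to the setting of Section~\ref{sec:generic}.

\subsection{Geodesic spanning trees}

Fix a root vertex $o\in X$ and a spanning tree $\cT$ in which the path from each vertex to $o$ is a geodesic of $X$. A path in $\cT$ is \emph{descending} if it moves toward $o$, and \emph{ascending} if it moves away from $o$. Edges of $X$ outside $\cT$ are \emph{non-tree edges}.

\begin{lemma}\label{lem:tree}
Let $M=l/2-4\rho$.
\begin{enumerate}[\upshape(i)]
\item Each non-tree edge $y$ lies on a face $F_y$ that contains at least $M$ edges of the descending path from each endpoint of $y$. The map $y\mapsto F_y$ is injective.
\item Distinct non-tree edges are at distance at least $M-\rho$.
\item Every face $F$ equals $F_y$ for some $y$, called its \emph{top}. Its boundary consists of the top, two descending paths from the top, called the \emph{sides}, and a path joining the lower ends of the sides, called the \emph{base}. Either the base is a vertex, or it has at most $\rho$ edges and consists of a non-tree edge $y'$, called the \emph{hump}, with a descending path from each endpoint of $y'$.
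\end{enumerate}
\end{lemma}

\begin{proof}
(i) The edge $y$ and the descending paths from its endpoints, followed until they merge at a vertex $w$, form a simple loop. A geodesic lying on a face has length at most $l/2$. So if the loop bounds a face, that face works. Otherwise, each of the two subpaths given by (S3) contains $y$ or has $w$ as an interior vertex. One of them therefore contains $y$ and does not have $w$ as an interior vertex. It has at least $l/2-3\rho-1\geq M$ edges on each descending path.

If $F_y=F_{y'}$ with $y\neq y'$, then $y'$ lies in the arc of length at most $8\rho$ that is left over by the descending paths from $y$. The descending paths from $y'$ would then run up along those from $y$, which is impossible.

(ii) Take a closest pair $y\neq y'$, at distance $d$. A shortest path between them lies in $\cT$, so the descending paths from its endpoints merge within $d$ steps. Thus $F_y$ and $F_{y'}$ share at least $M-d$ edges, and $M-d\leq\rho$.

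(iii) The cycle $\p F$ contains a non-tree edge. Removing all non-tree edges from it leaves geodesics of $\cT$, each of length at least $M-\rho$. If every non-tree edge $y\subset\p F$ has $F_y=F$, then there is only one, and the base is a vertex.

Suppose instead that $y'\subset\p F$ and $F_{y'}\neq F$. Each of the arcs starting at $y'$ descends along $F_{y'}$, so it reaches its lowest vertex within $\rho$ steps. It then ascends for at least $M-2\rho>\rho$ steps to a non-tree edge $y$, and this forces $F_y=F$. By injectivity, both arcs end at the same edge $y$. The base lies in $F\cap F_{y'}$, so it has at most $\rho$ edges.
\end{proof}

\begin{lemma}\label{lem:sparse}
If $A$ is a finite set of edges, then $\sum_F\max\{0,|A\cap\p F|-4\rho\}\leq|A|$.
\end{lemma}

\begin{proof}
All but at most $4\rho$ edges of a face $F$ lie on a side and have at least $\rho$ edges of that side below them. By (S2), a given edge is of this kind for at most one face.
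\end{proof}

We also need to know that the geodesics between two faces pass through a small gate.

\begin{lemma}\label{lem:gate}
Let $F_1\neq F_2$ be faces. Let $\sigma$ and $\sigma'$ be geodesics from $x_1,x_1'\in\p F_1$ to $x_2,x_2'\in\p F_2$, respectively. If each of $\sigma,\sigma'$ has at most $\rho$ edges on each $F_i$, then $d(x_i,x_i')\leq4\rho$ for some $i$.
\end{lemma}

\begin{proof}
Suppose not. Let $\alpha_i\subset\p F_i$ be a geodesic from $x_i$ to $x_i'$, and cyclically reduce the loop formed by $\sigma,\alpha_2,\sigma',\alpha_1$. Each $\alpha_i$ shares at most $\rho$ edges with each of the other three paths. So a subpath of $\alpha_i$ with more than $\rho$ edges survives.

By (S3), the reduced loop has a subpath $\pi$ of length at least $l-3\rho$ on a face $F$. The loop has at most $l/2+3\rho$ edges on $F_i$, so $F\neq F_1,F_2$. Hence $\pi$ has at most $\rho$ edges on each $\alpha_i$, and it cannot cross the surviving part of either. So $\pi$ uses only one of $\sigma,\sigma'$, and its length is at most $l/2+2\rho$. This is a contradiction.
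\end{proof}

\subsection{Coboundary expansion}

In this subsection and in Section~\ref{sec:action}, cochains have finite support and coefficients in $\Z/2$. We identify a cochain $c$ with its support and write $|c|$ for its size. A $1$-cochain $c$ is \emph{minimal} if $|c|\leq|c+\delta S|$ for every finite set of vertices $S$. A \emph{relation} is a $2$-cochain of the form $\delta c$. We write $[b]$ for the class of a $2$-cochain $b$ in $H^2_c(X;\Z/2)$, which is the group of $2$-cochains modulo relations.

\begin{prop}\label{prop:expansion}
There is $\theta=\theta(m,n)>0$ such that $|\delta c|\geq\theta l|c|$ for every minimal $1$-cochain $c$.
\end{prop}

\begin{proof}
Fix a tree $\cT$ as above. Since $m^2>q$, we can fix $j=j(m)$ with
\[
(m^{j-1}-1)^2q^{-2j}\geq4q^{-j}.
\]

Given a vertex $x$ and $t\leq j$, let $S_t$ be the set of endpoints of ascending paths from $x$ that have length at most $t$ and contain no edge of $c$. By the girth bound, $S_t$ spans a tree, so $(2m-2)|S_t|+2$ edges leave it. By minimality, at least half of these are not in $c$. All but two of them are ascending edges of $\cT$: the exceptions are the edge descending from $x$ and, by Lemma~\ref{lem:tree}(ii), at most one non-tree edge. Hence
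\[
|S_{t+1}|-|S_t|\geq(m-1)|S_t|-1.
\]
By induction, $(m-1)|S_t|-1\geq(m-2)m^t$. As $m\geq3$, at least $m^{j-1}$ ascending paths of length $j$ start at $x$ and avoid $c$.

A \emph{window} at $e\in c$ consists of $e$ and one such path from each endpoint of $e$. It is a reduced path of length $2j+1$. If $e$ is a non-tree edge, then a face containing a window at $e$ has base $e$.

Now let $e$ be a tree edge with lower endpoint $x$. If a face $F$ contains a window at $e$, then $x$ is an end of the base of $F$. If $F$ has a hump, then this is the only non-tree edge within distance $\rho$ of $x$, and one half of the window lies on the unique short path from $x$ to it. Discard the windows with such a half. This removes at most one choice of path at each endpoint of $e$.

So each $e\in c$ has at least $(m^{j-1}-1)^2$ windows left. If $F$ contains one of them, then the window contains the base of $F$ and the lowest $j$ edges of each side. Any other edge $e'\in c$ on $F$ is then the top of $F$, or lies on a side above at least $j$ edges of that side. In particular, $F$ arises from only one pair of an edge and a window.

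By (G2), the number of faces that arise is at least $(4-o(1))kq^{-j}|c|$. An edge $e'$ is the top of at most one face. It lies above $j$ edges of a side in at most $(1+o(1))kq^{-j}$ faces, since these all contain the same descending path of length $j+1$. So at least $kq^{-j}|c|$ faces contain exactly one edge of $c$, and these belong to $\delta c$.
\end{proof}

In particular, a nonzero relation has size at least $\theta l$. So the classes $[F]$ of faces are nonzero and pairwise distinct.

\begin{lemma}\label{lem:local}
If $[b]=[b']\neq0$, then $\dist(b,b')\leq l(|b|+|b'|+1)$.
\end{lemma}

\begin{proof}
Write $b+b'=\delta c$ with $c$ minimal, so that $|c|\leq|b|+|b'|$. Let $c'$ be the set of edges of $c$ that can be reached from a face of $b$ by a chain of edges of $c$ in which consecutive edges lie on a common face. If the inequality fails, then $b\cap b'=\emptyset$ and no face of $b'$ contains an edge of $c'$. It follows that $\delta c'=b$, a contradiction.
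\end{proof}

\subsection{Small relations}

Suppose two distinct edges at distance $d$ lie on more than one face. By (S2) and the girth bound, all faces containing both edges contain one fixed path of length at least $d+2$. Thus, by (G2):
\begin{equation}\label{eq:common}
\begin{split}
&\text{two adjacent edges lie on $(1+o(1))k/q$ common faces, and, for each fixed $A\geq1$,}\\
&\text{two edges at distance at least $A$ lie on at most $(1+o(1))kq^{-A-1}$ common faces.}
\end{split}
\end{equation}

\begin{lemma}\label{lem:edges}
There is $\eta=\eta(m,n)>0$ such that every nonzero relation of size at most $(1+\eta)k$ equals $\delta e$ for an edge $e$.
\end{lemma}

\begin{proof}
Let $c\neq0$ be minimal with $|\delta c|\leq3k/2$. By Proposition~\ref{prop:expansion}, $|c|\leq W$ for a constant $W=W(m,n)$. Fix $A$ with $W^2q^{-A}\leq1/10$. Divide $c$ into \emph{clusters}, the classes of the equivalence relation generated by being at distance at most $A$.

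A cluster $c'$ has bounded diameter. So it lies in a ball that we may identify with a ball in the Cayley tree of the free group. Give the set of unoriented lines in this tree the measure for which the lines containing a given path of length $t$ have mass $q^{1-t}$. Let $\lambda(c')$ be the mass of the lines that contain an odd number of edges of $c'$. By (S2) and (G2),
\[
|\delta c'|=(1+o(1))\,k\,\lambda(c').
\]

We claim that $\lambda(c')\geq1$, with equality only if $\delta c'=\delta e$ for an edge $e$. Color the vertices of the tree black and white so that the color changes exactly across $c'$. This colors the ends, and $\lambda(c')$ is the mass of the lines with one end of each color. Both colors occur among the ends, since otherwise $c'$ would be the coboundary of a finite set, contradicting minimality.

Let $g(x)$ be the visual measure, seen from $x$, of the set of black ends. There is an edge $e=xy$ with $g(x)\geq1/2>g(y)$. Let $a$ be the proportion of white ends on the side of $e$ containing $x$, and let $b$ be the proportion of black ends on the side containing $y$. Then
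\[
g(x)=\frac{q(1-a)+b}{q+1},\qquad g(y)=\frac{(1-a)+qb}{q+1},
\]
so $a,b\leq1/2$. The two-colored lines through $e$ have mass at least $(1-a)(1-b)$. The measure on lines with both ends on one side of $e$ has density at least $q$ with respect to the product of the normalized visual measures. So the two-colored lines on the two sides have mass at least $qa(1-a)$ and $qb(1-b)$. Therefore
\[
\lambda(c')\geq1+(q/2-1)(a+b).
\]
If $a=b=0$, then $c'+e$ is the coboundary of a finite set of vertices in the ball. This proves the claim.

By~\eqref{eq:common}, at most $k/10$ faces meet two different clusters. So two clusters would give $|\delta c|\geq(2-1/5-o(1))k$, and hence $c$ is a single cluster. Up to translation in the tree there are finitely many possible clusters, independently of $l$. So the values of $\lambda$ larger than $1$ are bounded away from $1$, and the lemma follows.
\end{proof}

\section{The conformal dimension of a generic group}\label{sec:confdim}

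In this section $n\leq m-2$ and cochains are real-valued. We build a cocycle by starting from a single edge and repeatedly spreading the error over the faces where it occurs. The next lemma is the source of the bound on $n$.

\begin{lemma}\label{lem:pieces}
For every face $P$, we have $\sum_{F\neq P}|F\cap P|^2\leq\big(\frac n{m-1}+o(1)\big)l^2$, where $|F\cap P|$ is the number of common edges.
\end{lemma}

\begin{proof}
The square of the length of a path is the number of its edges plus twice the number of its subpaths of length at least two. The cycle $\p P$ has $l$ subpaths of each length $t\leq\rho$. By (G2), each lies on at most $(1+o(1))kq^{1-\min\{t,l_0\}}$ faces. So the sum is at most
\[
(1+o(1))\,lk\Big(1+2\sum_{t\geq2}q^{1-t}+2\rho q^{1-l_0}\Big)=(1+o(1))\,lk\,\frac m{m-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_confdim}]
Let $\xi\neq\xi'$ be points of $\p G$, and let $\gamma$ be a geodesic line between them. We find a function as in Theorem~\ref{thm:BK} that separates them, with an exponent $p<2$ independent of $\xi$ and $\xi'$.

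If some face shares more than $3\rho$ edges with $\gamma$, choose an edge $e_0$ of this overlap with at least $\rho$ edges of the overlap on each side. Otherwise choose any edge $e_0$ of $\gamma$. In both cases, by (S2), at most one face contains $e_0$ and shares more than $3\rho$ edges with $\gamma$. Choose the tree $\cT$ to be rooted at an endpoint $o$ of $e_0$ and to contain $\gamma$.

\smallskip\noindent\emph{Parents.}
For a face $P$, let $U(P)$ be the set of edges on its sides that have at least $3\rho$ edges of the side below them. Then $|U(P)|\geq l-8\rho$, and the sets $U(P)$ are pairwise disjoint. Say that $P$ is a \emph{parent} of a face $F\neq P$ if $\p F$ contains an edge of $U(P)$.

In this case, the descending path through that edge follows $F$ to an end of the base of $F$, in at most $\rho$ steps. It then follows $P$ for more than $2\rho$ further steps. If $F$ has no hump, this determines $P$. If $F$ has a hump $y'$, it forces $P=F_{y'}$. So a face has at most one parent, and the parent contains more than $2\rho$ edges of the descending path from each end of its base. In particular, faces containing $o$ have no parent.

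Let $\cF_1$ be the set of faces containing $e_0$, and let $\cF_{g+1}$ be the set of faces whose parent is in $\cF_g$.

\smallskip\noindent\emph{The cocycle.}
Orient all faces. Let $\chi_P$ be the $1$-cochain with value $1/|U(P)|$ on each edge of $U(P)$, oriented along $\p P$, and zero elsewhere. Thus $\delta\chi_P(P)=1$. Let $\omega_0$ be the indicator of the oriented edge $e_0$, and define
\[
d_1=\delta\omega_0,\qquad\omega_g=-\sum_Pd_g(P)\chi_P,\qquad d_{g+1}=d_g+\delta\omega_g.
\]
Then $d_g$ is supported on $\cF_g$. If $F$ has parent $P$, then
\[
|d_{g+1}(F)|\leq|d_g(P)|\,\frac{|F\cap P|}{l-8\rho}.
\]
Hence $\|d_g\|_\infty\leq(2\rho/l)^{g-1}$. By Lemma~\ref{lem:pieces}, we also have $\|d_{g+1}\|_2\leq\kappa\|d_g\|_2$ for a constant $\kappa<1$.

Now $\|\omega_g\|_2\leq\|d_g\|_2$, and $\omega_g$ is supported on at most $l^{3g}$ edges. By H\"older's inequality, $\sum_g\|\omega_g\|_p$ converges whenever $p<2$ and $l^{3(1/p-1/2)}\kappa<1$. Fix such a $p$. The sum $\omega=\sum_{g\geq0}\omega_g$ is a cocycle in $\ell^p$, so $\omega=\delta u$ for a function $u$ on $G$.

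\smallskip\noindent\emph{Continuity.}
Let $\pi$ be a finite or infinite ascending path from $o$. Say that a face \emph{follows} $\pi$ if it shares more than $2\rho$ edges with $\pi$. The overlap is then an initial segment of one of its sides. We claim that at most one face of each $\cF_g$ follows $\pi$.

For $g=1$, any such face contains the first $2\rho$ edges of $\pi$, so the claim holds by (S2). Suppose $F,F'\in\cF_{g+1}$ follow $\pi$, from vertices $b$ and $b'$, with $b'$ not below $b$. Their parents follow $\pi$, so by induction they are the same face $P$. By (S2), $P$ contains the segment of $\pi$ from $b$ to $b'$. As $P\neq F$, this segment has length at most $\rho$. So $F$ and $F'$ share more than $\rho$ edges, and $F=F'$.

If $U(P)$ meets $\pi$, then $P$ follows $\pi$. So for $g\geq1$,
\begin{equation}\label{eq:ray}
\sum_{e\subset\pi}|\omega_g(e)|\leq\frac{l/2}{l-8\rho}\Big(\frac{2\rho}l\Big)^{g-1}.
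\end{equation}
Each $\omega_g$ has finite support. So the variation of $u$ on the part of $\pi$ outside $B(o,R)$ tends to zero as $R\to\infty$, uniformly in $\pi$. If two vertices have large Gromov product at $o$, then their descending paths come within a bounded distance of each other far from $o$, where $\omega$ is small. Therefore $u$ extends continuously to $\p G$.

\smallskip\noindent\emph{Separation.}
The integral of $\omega_0$ along $\gamma$ is $\pm1$. By the choice of $e_0$, at most one face $P\in\cF_1$ has $U(P)$ meeting $\gamma$. That face has at most $l/2$ edges on $\gamma$, so $\omega_1$ contributes at most $1/2+o(1)$ in absolute value. By~\eqref{eq:ray}, applied to the two halves of $\gamma$, the remaining terms contribute $o(1)$. Hence $u(\xi)\neq u(\xi')$, and Theorem~\ref{thm:BK} gives $\Confdim(\p G)\leq p<2$.
\end{proof}

\section{Action rigidity for generic groups}\label{sec:action}

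In this section $m\geq3$ and $n\geq1$ are arbitrary. All that remains to be proved is the following statement.

\begin{thm}\label{thm:envelope}
The only uniform subgroup of $\Homeo(\p G)$ that contains $G$ is $G$ itself.
\end{thm}

Let $H$ be the closure of such a subgroup, and let $\phi_h$ be as in Lemma~\ref{lem:uniform}. We regard $\phi_h$ as a map from a \emph{source} copy of $X$ to a \emph{target} copy. Edges and faces of the source are denoted $e$ and $F$, and those of the target are denoted $f$ and $R$. A pair $(g,g')\in G\times G$ acts on $H$ by $h\mapsto ghg'^{-1}$, on the target by $g$, and on the source by $g'$. The words \emph{invariant} and \emph{equivariant} refer to this action. For random objects they refer to the law.

\subsection{Averaging}

The group $H$ contains a lattice, so it is unimodular. Normalize its Haar measure $\mu$ so that $G$ has covolume $1$.

Let $Y(h,b)\geq0$ be an invariant random function of $h$ and of a target cell $b$ of some fixed dimension. Its \emph{mean} is
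\[
\langle Y\rangle=\sum_b\int_{H/G}\mathbb E\,Y(h,b)\,d\mu(h),
\]
where $b$ runs over representatives of the $G$-orbits. For source cells we integrate over $G\backslash H$ instead. If $w(h,a,b)\geq0$ is an invariant random function of $h$ and two cells, then
\begin{equation}\label{eq:mtp}
\Big\langle\sum_aw(h,a,b)\Big\rangle=\Big\langle\sum_bw(h,a,b)\Big\rangle.
\end{equation}
This is the mass transport principle. If the cells lie in different copies of $X$, then both sides unfold to $\sum_{a,b}\int_H\mathbb E\,w\,d\mu$, with $a$ and $b$ running over orbit representatives. If they lie in the same copy, it follows from the invariance of the measure on the quotient.

\subsection{Sparse representatives}

A \emph{path system} for $h$ assigns to each source edge $e$, with endpoints $x$ and $y$, a reduced path $\gamma_e$ from $\phi_h(x)$ to $\phi_h(y)$, of length bounded independently of $e$. For a source face $F$, let $\gamma_F$ be the loop obtained by concatenating the paths $\gamma_e$ around $\p F$. Let $\Area(F)$ be the least number of faces in a van Kampen diagram for $\gamma_F$.

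A path system extends to a proper cellular map $X\to X$ at bounded distance from $\phi_h$. The induced map $h^*$ on $H^2_c(X;\Z/2)$ depends only on $h$, and this defines a right action of $H$. The class $h^*[R]$ is represented by
\begin{equation}\label{eq:rep}
b_R=\{F\mid R\text{ occurs an odd number of times in a diagram for }\gamma_F\}.
\end{equation}
The parity does not depend on the diagram, since $X$ is contractible and $2$-dimensional.

Choose a $G$-equivariant family of geodesics $\sigma(x,y)$ between ordered pairs of vertices. This gives the \emph{geodesic path system}. Its lengths and areas are bounded independently of $h$, but we have no control of the bound in terms of $l$. The next proposition removes this dependence.

\begin{prop}\label{prop:area}
There is an equivariant random path system such that $\mathbb E\Area(F)\leq25\rho$ for every $h$ and every $F$.
\end{prop}

\begin{proof}
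We describe a random operation on path systems. Choose an edge $z_R$ of each target face $R$, uniformly and independently. A position on a path $\gamma_e$, meaning an occurrence of an edge, is \emph{$R$-deep} if it is the center of a subpath of $\gamma_e$ of length $2\rho+1$ that lies on $R$. By (S2), a position is $R$-deep for at most one $R$. At each $R$-deep position whose edge is $z_R$, replace this edge by the complementary path around $R$. Then freely reduce each path.

Fix $F$, and let $\Delta$ be a diagram for $\gamma_F$ with $A=\Area(F)$ faces. Mark the vertices of $\Delta$ at which the paths $\gamma_e$ begin and end, and also all vertices of valence at least three. The paths $\gamma_e$ are reduced, so every vertex of valence one is marked. The marked vertices cut the $1$-skeleton into arcs. At most $l$ marked vertices have valence less than three, so by Euler's formula there are at most $3(A+l)$ arcs.

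Call an edge of $\Delta$ \emph{regular} if its arc has at least $\rho$ edges on each side of it. At most $6\rho(A+l)$ edges are irregular. Since $\Delta$ is minimal, an arc between two faces has length at most $\rho$. So each regular edge is of one of two kinds.
\begin{enumerate}[(a)]
\item It lies on exactly one face of $\Delta$, which maps to some $R$. Then the boundary of $\Delta$ traverses it once, at an $R$-deep position.
\item It lies on no face. Then the boundary traverses it twice, and either both positions are replaced or neither is.
\end{enumerate}

We build a diagram for the new loop. If an edge of kind (a) is replaced, delete it together with its face. If an edge of kind (b) is replaced, substitute the complementary path for it. For each replaced position on an irregular edge, attach one new face.

A face of $\Delta$ mapping to $R$ survives only if its edge over $z_R$ is irregular. A position is replaced with probability at most $1/l$. So each side of an irregular edge contributes at most $1/l$ to the expected number of faces in the new diagram. This expected number is therefore at most
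\[
\frac{12\rho(A+l)}l\leq12\rho+\frac A2.
\]

Start with the geodesic path system and apply the operation repeatedly, with independent choices. The initial areas are uniformly bounded, so after a fixed finite number of rounds every expected area is at most $25\rho$. The lengths remain uniformly bounded.
\end{proof}

\subsection{Faces are sent to faces}

\begin{prop}\label{prop:most}
For each face $R$, the set of $h\in H/G$ for which $h^*[R]$ is the class of a face has measure $1-o(1)$.
\end{prop}

\begin{proof}
For each $h$ and $R$, let $b_R$ be the random cochain given by~\eqref{eq:rep} and Proposition~\ref{prop:area}. We use an independent copy of the path system for each $R$, so the $b_R$ are independent given $h$. Put
\[
\mult(F)=\#\{R\mid F\in b_R\}.
\]
Then $\mathbb E\mult(F)\leq25\rho$ for all $h$ and $F$. By~\eqref{eq:mtp}, $\langle|b_R|\rangle\leq C\rho$.

For each target edge $f$, the sum of the faces containing $f$ is a relation. Since $h^*$ is linear, there is a minimal $1$-cochain $c_f$ with
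\begin{equation}\label{eq:cf}
\delta c_f=\sum_{R\supset f}b_R.
\end{equation}
The group $G\times G$ acts freely on the pairs $(h,f)$, so $c_f$ can be chosen equivariantly. Put $A_e=\{f\mid e\in c_f\}$. Proposition~\ref{prop:expansion} and~\eqref{eq:mtp} give
\[
\langle|A_e|\rangle=\langle|c_f|\rangle\leq\frac1{\theta l}\Big\langle\sum_{R\supset f}|b_R|\Big\rangle=\frac1\theta\langle|b_R|\rangle\leq C\rho.
\]

Orient the edges by the generators, and write $\iota(e)$ for the initial vertex. Say that a $1$-cochain $c$ \emph{singles out} a face $F$ if, for some $e_1,e_2\in c$, the face $F$ contains the first $\rho+1$ or the last $\rho+1$ edges of $\sigma(\iota(e_1),\iota(e_2))$. By (S2), $c$ singles out at most $2|c|^2$ faces.

Call a target face $R$ \emph{bad} if one of the following holds.
\begin{enumerate}[(1)]
\item Some $F\in b_R$ has $\mult(F)>l^{1/4}$.
\item Some edge $e$ has $|A_e\cap\p R|\geq l^{1/2}$.
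\item More than $l/10$ edges $f$ of $R$ have $|c_f|>l^{1/4}$.
\item For more than $l/10$ edges $f$ of $R$, we have $|c_f|\leq l^{1/4}$, and $c_f$ singles out some $F\in b_R$ with $\mult(F)\leq l^{1/4}$.
\end{enumerate}
We bound the mean of the indicator of each event.

For (1), independence shows that, given $F\in b_R$, the expectation of $\mult(F)$ is at most $25\rho+1$. So the mean is at most $C\rho^2l^{-1/4}$. For (2), Lemma~\ref{lem:sparse} shows that each $e$ accounts for at most $2|A_e|l^{-1/2}$ faces. By~\eqref{eq:mtp}, the mean is at most $C\rho l^{-1/2}$. For (3), each edge lies on at most $2k$ faces, so Markov's inequality bounds the mean by $C\rho l^{-1/4}$. For (4), each $f$ is counted for at most $2l^{1/2}\cdot l^{1/4}$ faces $R$, so the mean is at most $Cl^{-1/4}$. Thus the indicator that $R$ is bad has mean $o(1)$.

It remains to show that $|b_R|=1$ when $R$ is not bad. We have $b_R\neq\emptyset$, because $h^*[R]\neq0$. Suppose $b_R$ contains distinct faces $F_1$ and $F_2$.

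Discard the edges of $R$ that lie on a face $R'\neq R$ with $F_1\in b_{R'}$ or $F_2\in b_{R'}$. Since (1) fails, there are at most $2\rho l^{1/4}$ of these. Discard also the edges counted in (3) and (4). At least $l/2$ edges remain.

Let $f$ be one of them. By~\eqref{eq:cf}, both $F_1$ and $F_2$ lie in $\delta c_f$. So there are edges $e_i(f)\in c_f\cap\p F_i$ for $i=1,2$. Neither face is singled out by $c_f$. By (S2), the geodesic $\sigma(\iota(e_1(f)),\iota(e_2(f)))$ therefore has at most $\rho$ edges on each $F_i$.

Fix one remaining edge $f_0$. By Lemma~\ref{lem:gate}, for each remaining $f$ there is an $i$ such that $\iota(e_i(f))$ is within $4\rho$ of $\iota(e_i(f_0))$. At most $20\rho$ edges of $F_1$ and $F_2$ qualify. So a single edge $e$ belongs to $c_f$ for at least $l/(40\rho)\geq l^{1/2}$ edges $f$ of $R$. Then (2) holds, a contradiction.
\end{proof}

\begin{lemma}\label{lem:all}
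The group $H$ permutes the classes of faces, and it does so faithfully.
\end{lemma}

\begin{proof}
For the geodesic path system, the size of $b_R$ is bounded independently of $h$ and $R$, and $\phi_h$ maps each face of $b_R$ within a bounded distance of $R$. So by Lemma~\ref{lem:local} there is $D_0$, which may depend on $H$ and $l$, such that
\begin{equation}\label{eq:near}
h^*[R]=[F]\quad\Longrightarrow\quad\dist(\phi_h(F),R)\leq D_0.
\end{equation}
If $h$ fixes the class of every face, then $\phi_h$ is at bounded distance from the identity, and so $h=1$.

Fix $R$, and let $U\leqslant H$ be the stabilizer of $[R]$. It is a Borel subgroup, and it is relatively compact by~\eqref{eq:near}. By Proposition~\ref{prop:most}, countably many cosets of $U$ cover a set of positive measure. So $U$ has positive measure, and is therefore open and compact.

The $G$-orbits in the $H$-orbit of $[R]$ correspond to the double cosets $UhG$. Since $G$ is discrete and torsion-free, it meets each conjugate of $U$ trivially. Hence all the sets $UhG/G\subset H/G$ have the same measure $\mu(U)$. At most $n$ of them correspond to classes of faces. If one of them did not, then the complement of the set in Proposition~\ref{prop:most} would have measure at least $1/(n+1)$. This is impossible for large $l$.
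\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:envelope}]
Let $h\in H$. By Lemma~\ref{lem:all}, $h^*$ induces a permutation of the faces of $X$. As $h^*$ is linear, this permutation carries relations to relations of the same size. Each $\delta e$ has size $(1+o(1))k$, so by Lemma~\ref{lem:edges} these relations are permuted.

By~\eqref{eq:common}, the relation $\delta e$ determines $e$, and the size of $\delta e\cap\delta e'$ determines whether $e$ and $e'$ are adjacent. The vertices of $X$ correspond to the maximal sets of pairwise adjacent edges. So the permutation of faces is induced by a cellular automorphism $\alpha$ of $X$.

At each vertex, $\alpha$ induces a permutation of the $2m$ labels of outgoing edges. The two edges labeled $a$ and $b$ lie on $N(a^{-1}b)$ common faces. By (G3), the permutation preserves every unordered pair of labels, so it is trivial. Thus $\alpha$ is the action of an element of $G$. Since $H$ acts faithfully on the classes of faces, $h\in G$.
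\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_action}]
The image of $\Isom(Y)$ in $\Homeo(\p G)$ is a uniform group containing $G$. By Theorem~\ref{thm:envelope} it equals $G$. The kernel $K$ is closed and moves points a bounded distance, so it is compact. Thus $\Isom(Y)=K\rtimes G$. The group $G$ is discrete in $\Homeo(\p G)$, so $K$ is open, and $\Isom(Y)$ is compact-by-discrete. Any group acting geometrically on $Y$ then maps to $G$ with finite kernel and finite-index image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_onerel}]
The boundary of $G$ is a Menger curve, and $\Confdim(\p G)<2$ by Theorem~\ref{thm_confdim}. By Lemma~\ref{lem:metric} and Theorem~\ref{thm:metric}, the group $\QI(G)\leqslant\Homeo(\p G)$ is uniform. So $\QI(G)=G$ by Theorem~\ref{thm:envelope}.

A finitely generated group quasi-isometric to $G$ maps to $\QI(G)=G$ and acts properly and cocompactly on distinct triples in $\p G$. So the kernel of this map is finite and its image has finite index. Finally, if $G$ and $G'$ both satisfy the conclusion of Theorem~\ref{thm_main} and are quasi-isometric, then $G\cong\QI(G)\cong\QI(G')\cong G'$.
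\end{proof}

\end{document}
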